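\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\p{\partial}
\def\dist{\mathop{\rm dist}\nolimits}
\def\supp{\mathop{\rm supp}\nolimits}

\begin{document}

\title[Interior estimates for the constant scalar curvature equation]{Interior estimates for the constant scalar curvature equation and the complex Pogorelov problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the constant scalar curvature equation (CSCK) for K\"ahler potentials on a domain in $\C^n$. The main result is an interior estimate of Pogorelov type. On a sublevel set that stays away from the boundary, the metric and all its derivatives are controlled by a H\"older norm of the potential and by bounds for the volume ratio and the scalar curvature. No bound on second derivatives is assumed. For the complex Monge-Amp\`ere equation we prove that H\"older continuous weak solutions are smooth on such sets. As an application, solutions of class $C^{1,\beta}$ are smooth for $\beta>1-2/n$, which is the optimal range. H\"older continuity is essential: we construct a solution of $\det(u_{i\bar j})=1$ with zero boundary value on a hyperconvex domain in $\C^2$ that has interior singularities. The proof combines a smoothing that preserves a lower bound of scalar curvature with a weighted integral inequality that acts as a two-constants theorem.
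\end{abstract}
\maketitle

\section{Introduction}

Let $(M,[\omega])$ be a compact K\"ahler manifold. Calabi's problem \cite{Calabi} of finding a metric with constant scalar curvature (CSCK) in $[\omega]$ leads to a fourth order equation, and any variational approach to it needs a regularity theory. He and Zeng \cite{HZ} proved that a weak solution is smooth if its metric is bounded above and below. Chen and Cheng \cite{CC1,CC2} then found a priori estimates that depend only on the entropy, and showed that all finite energy minimizers of the K-energy are smooth. Their estimates are the analytic part of the recent solutions of the uniform Yau-Tian-Donaldson conjecture \cite{BJ,Trusiani}. All these arguments use the compactness of $M$. He and Zeng drew attention to this, and asked what remains true locally.

This paper is about the local theory. Let $u$ be a smooth strictly plurisubharmonic (psh) function on an open set $\Omega\subset\C^n$, $n\geq2$. The equation is
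\begin{equation}\label{csck}
R_u:=-u^{i\bar j}\p_i\p_{\bar j}\log\det(u_{k\bar l})=\underline R,
\end{equation}
where $\underline R$ is a constant. K\"ahler-Einstein metrics are solutions. Their potentials satisfy a complex Monge-Amp\`ere equation of the form
\begin{equation}\label{ma}
\det(u_{i\bar j})=e^{f(z,u)},\qquad f\in C^\infty(\Omega\times\R).
\end{equation}
There is no interior estimate for \eqref{csck} without a further hypothesis. Indeed, with $z=(z',z_n)$, the function
\begin{equation}\label{pog}
(1+|z_n|^2)^{2/n}\,|z'|^{2-2/n}
\end{equation}
is a singular weak solution of \eqref{ma} with constant $f$; see \cite{Blocki99,He} for examples of this kind. Chen and Cheng \cite{CC1} proved an interior estimate for \eqref{csck} under the hypothesis that the metric and its inverse are bounded in $L^p$, $p>3n(n-1)$. That is already a strong assumption on second derivatives.

For the real Monge-Amp\`ere equation the right hypothesis has long been known. Pogorelov \cite{Pog} showed that a solution is smooth on any sublevel set that does not reach the boundary. Such sets are also the setting of Caffarelli's theory \cite{Caf}, and of the interior estimates of Trudinger-Wang \cite{TW} and Donaldson \cite{Don} for the real analogues of \eqref{csck}. The complex question is the following.

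\begin{prob}\label{prob}
Let $u$ solve \eqref{csck} or \eqref{ma}, with $u=0$ on $\p\Omega$. Are there estimates on $\{u<-\delta\}$ that depend only on low order norms of $u$?
\end{prob}

To our knowledge this has remained open even for $\det(u_{i\bar j})=1$, and even if the Lipschitz norm of $u$ is allowed. Pogorelov's computation does not carry over, and the argument of Schulz \cite{Schulz} has a gap; see \cite{Blocki00}. The known results on \eqref{ma} assume more. B\l ocki \cite{Blocki00} treated convex domains. B\l ocki and Dinew \cite{BD} proved smoothness of solutions in $W^{2,p}$, $p>n(n-1)$, and Li, Li and Zhang \cite{LLZ} treated solutions in $C^{1,\beta}$ with $\beta$ close to $1$. Cheng and Xu \cite{CX} studied small perturbations of the ball. The recent $C^{2,\alpha}$ estimate of Li, Wang and Zheng \cite{LWZ} concerns compact manifolds.

We show that a H\"older norm with any positive exponent suffices. We also allow $u$ to be compared with an arbitrary psh function in place of a constant. Write $\Omega_\delta=\{z\in\Omega:\dist(z,\p\Omega)>\delta\}$, let $B(r)$ be the ball of radius $r$ about the origin, and let $I$ be the identity matrix. Our main result is the following.

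\begin{thm}\label{main}
Let $\Omega\subset B(\Lambda)$ and $0<\alpha<1$. Let $u$ be a smooth solution of \eqref{csck} in $\Omega$ with
\[
\|u\|_{C^\alpha(\Omega)}\leq\Lambda,\qquad|\log\det(u_{i\bar j})|\leq\Lambda,\qquad|\underline R|\leq\Lambda .
\]
Let $\psi$ be a psh function on $\Omega$ with $\psi\leq u$ on $\Omega\setminus\Omega_\delta$. Then on $\{u<\psi-\delta\}$ we have
\begin{equation}\label{est}
C^{-1}I\leq(u_{i\bar j})\leq CI,\qquad|D^ku|\leq C_k ,
\end{equation}
where $C=C(n,\alpha,\Lambda,\delta)$ and $C_k=C_k(n,\alpha,\Lambda,\delta)$.
\end{thm}

Problem \ref{prob} is the case where $\psi$ is a negative constant. The constants do not depend on the shape of $\p\Omega$. For \eqref{ma} the method applies to weak solutions, in the sense of Bedford and Taylor \cite{BT}.

\begin{thm}\label{mainma}
Let $u$ be a locally H\"older continuous psh weak solution of \eqref{ma} in $\Omega$. If $\psi$ is psh and $\{u<\psi\}$ is relatively compact in $\Omega$, then $u$ is smooth near every point of $\{u<\psi\}$.
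\end{thm}

Pogorelov's theorem needs no assumption on the modulus of continuity, since convexity supplies one. In the complex case the assumption can hardly be weakened.

\begin{thm}\label{example}
For every $\theta\in(0,1)$ there is a bounded hyperconvex domain $\Omega\subset\C^2$ on which the psh solution of
\[
\det(u_{i\bar j})=1\ \text{ in }\Omega,\qquad u=0\ \text{ on }\p\Omega
\]
has the modulus of continuity $C\exp(-|\log r|^\theta)$ for small $r$, but is not $C^2$ in $\Omega$.
\end{thm}

H\"older continuity corresponds to $\theta=1$. Solutions with a poor modulus of continuity along a whole complex line appear in \cite{WW}. The point of Theorem \ref{example} is that the singular set is a piece of a line that ends inside the domain.

We give four applications. The first is the optimal local regularity threshold. It is the complex counterpart of a theorem of Urbas \cite{Urbas}; the same exponent occurs in the work of Dinew and Dinew \cite{DD} on minimum sets.

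\begin{cor}\label{threshold}
Let $u$ be psh on $B(2)$ with $\|u\|_{C^1}\leq\Lambda$ and
\[
|Du(z)-Du(\tilde z)|\leq\varepsilon(|z-\tilde z|)\,|z-\tilde z|^{1-2/n},
\]
where $\varepsilon$ is a positive increasing function with $\varepsilon(0+)=0$.
\begin{enumerate}
\item If $u$ is a smooth solution of \eqref{csck} with $|\log\det(u_{i\bar j})|\leq\Lambda$ and $|\underline R|\leq\Lambda$, then \eqref{est} holds on $B(1)$, with constants depending only on $n,\Lambda,\varepsilon,k$.
\item If $u$ is a weak solution of \eqref{ma}, then $u$ is smooth in $B(1)$.
\end{enumerate}
\end{cor}

This covers $u\in C^{1,\beta}$ for every $\beta>1-2/n$, and $u\in C^1$ when $n=2$. Both statements fail if $\varepsilon$ is only bounded (Remark \ref{sharp}). Next, singularities propagate to the boundary, and small sets are removable.

\begin{cor}\label{singular}
Let $u$ be a locally H\"older continuous psh weak solution of \eqref{ma}. Let $\Sigma$ be the complement of the largest open set where $u$ is smooth, and let $B\Subset\Omega$ be a ball centered on $\Sigma$.
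\begin{enumerate}
\item If $\chi$ is continuous and psh near $\Sigma\cap\bar B$, then its maximum over $\Sigma\cap\bar B$ is attained on $\p B$.
\item The set $\Sigma\cap\bar B$ has positive two-dimensional Hausdorff measure.
\end{enumerate}
\end{cor}

The example \eqref{pog} shows that the dimension two is optimal. The third application extends the theorem of \cite{Blocki00} on convex domains.

\begin{cor}\label{lipschitz}
Let $\Omega$ be a bounded pseudoconvex domain with Lipschitz boundary, and let $f\in C^\infty(\C^n)$. Then the psh solution of $\det(u_{i\bar j})=e^f$ with $u=0$ on $\p\Omega$ is smooth in $\Omega$.
\end{cor}

The last is a Liouville theorem. It assumes neither completeness nor any bound on the Hessian; compare \cite{CC1,LS}.

\begin{cor}\label{liouville}
Let $u$ be a smooth solution of $R_u=0$ on $\C^n$ with $\log\det(u_{i\bar j})$ bounded. If $u\geq c|z|^2-C$ and $|Du|\leq C(1+|z|)$ for some $c,C>0$, then $u$ is a quadratic polynomial.
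\end{cor}

We now describe the proof. In Section 2 we approximate $u$, with error $t$, by smooth potentials $v^t$ that keep the bounds of the volume ratio and a lower bound of the scalar curvature. Because $u$ is H\"older continuous, the Hessian of $v^t$ is bounded by a fixed, possibly large, power of $1/t$. The equation for $v^t$ is a step of the Ricci iteration \cite{Rub}, and it is also Berman's regularization of envelopes \cite{Berman}. We solve it with an obstacle, so that the translation argument of \cite{BT} replaces boundary estimates.

In Section 3 we prove a local form of the $W^{2,p}$ inequality of Chen-He \cite{CH} and Chen-Cheng \cite{CC1}, with the weight $e^{-pk(v^t-\psi)}$. The main idea, carried out in Section 4, is to let $k$ grow like $\log(1/t)$. The inequality then interpolates between the region where the Hessian is known to be bounded and the polynomial bound further out. Slightly beyond the first region, the Hessian of $v^t$ is therefore bounded by a \emph{small} power of $1/t$. A small power improves itself to a uniform bound, so the good region grows by a definite proportion, and we iterate. The corollaries are proved in Section 5, and Theorem \ref{example} in Section 6.

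Theorem \ref{main} has two limitations. It assumes bounds for the volume ratio. It is also an a priori estimate: we treat weak solutions of \eqref{ma}, but not distributional solutions of \eqref{csck}.

\section{Approximation with a lower bound of scalar curvature}

We write $\Delta_0=\sum\p_i\p_{\bar i}$. For a smooth strictly psh function $v$ we put
\[
F_v=\log\det(v_{i\bar j}),\qquad\Delta_v=v^{i\bar j}\p_i\p_{\bar j},\qquad\tau=\Delta_0v,\qquad w=\sum v^{i\bar i}.
\]
Thus $R_v=-\Delta_vF_v$. In terms of eigenvalues one checks that
\begin{equation}\label{traces}
\tau\leq e^{F_v}w^{n-1},\qquad ne^{-F_v/n}\leq w\leq e^{-F_v}\tau^{n-1},\qquad\tau w\geq1 .
\end{equation}
We denote by $h_{(r)}$ the convolution of $h$ with a standard radial mollifier supported in $B(r)$. If $h$ is psh, then $h\leq h_{(r)}$.

For bounded psh functions, relations involving $\det(u_{i\bar j})$ are meant in the sense of \cite{BT}. We use the comparison principle and the following characterization \cite{GLZ}. For bounded $F$, the inequality $\det(u_{i\bar j})\geq e^F$ holds if and only if
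\begin{equation}\label{linear}
a^{i\bar j}u_{i\bar j}\geq ne^{F/n}
\end{equation}
as distributions, for every constant positive Hermitian matrix $a$ with $\det a=1$. By Jensen's inequality, an average of translates of $u$ then satisfies the same inequality, with $F$ replaced by the corresponding average. In particular
\begin{equation}\label{mollify}
\det\big((u_{(r)})_{i\bar j}\big)\geq e^{F_{(r)}} .
\end{equation}

The next definition lets us treat \eqref{csck} and \eqref{ma} together. From now on $\Lambda\geq1$, $0<\alpha<1$ and $\Omega\subset B(\Lambda)$.

\begin{defn}\label{adm}
A psh function $u$ on $\Omega$ is \emph{admissible} if $\|u\|_{C^\alpha(\Omega)}\leq\Lambda$, if $\det(u_{i\bar j})=e^F$ with $F$ continuous and $|F|\leq\Lambda$, and if one of the following holds.
\begin{enumerate}
\item[(a)] The function $u$ is smooth and $R_u\geq-\Lambda$. In this case we put $\sigma=0$.
\item[(b)] There is a continuous psh function $\sigma$ such that $|\sigma|\leq\Lambda$ and $\sigma-F$ is psh.
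\end{enumerate}
\end{defn}

\begin{prop}\label{approx}
Let $u$ be admissible and $0<s<1$. There are $t_0,C>0$, depending only on $n,\alpha,\Lambda,s$, with the following property. For each $0<t\leq t_0$ there are a smooth strictly psh function $v=v^t$ and a smooth psh function $\sigma^t$ on $\Omega_{4s}$ such that
\begin{equation}\label{ap1}
|v-u|\leq3\Lambda t,\qquad|F_v|\leq3\Lambda,\qquad|\sigma^t|\leq\Lambda,\qquad\Delta_v(F_v-\sigma^t)\leq3\Lambda,
\end{equation}
and
\begin{equation}\label{ap2}
\Delta_0v\leq Ct^{-4/\alpha}.
\end{equation}
\end{prop}

\begin{proof}
Put $r=t^{2/\alpha}$, and choose $t_0<1/3$ so that $r<s$. Then $0\leq u_{(r)}-u\leq\Lambda t^2$. Fix $\eta\in C_0^\infty(\Omega_{2s})$ with $0\leq\eta\leq1$, $\eta=1$ on $\Omega_{3s}$ and $|D^2\eta|\leq Cs^{-2}$. On $\Omega_s$ define
\[
g=u_{(r)}-t\sigma_{(r)},\qquad\underline v=u_{(r)}-2\Lambda t,\qquad\Theta=\underline v+5\Lambda t\,\eta .
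\]
Call a bounded psh function $\phi$ a subsolution if
\[
\det(\phi_{i\bar j})\geq e^{(\phi-g)/t}.
\]
By \eqref{mollify}, $\underline v$ is a subsolution, since $(\underline v-g)/t\leq-\Lambda$. Let $v$ be the regularized upper envelope of all subsolutions on $\Omega_s$ that lie below $\Theta$. The maximum of two subsolutions is a subsolution, so by Choquet's lemma $v$ is a subsolution too. We have $\underline v\leq v\leq\Theta$, and hence $v=\underline v=\Theta$ outside $\supp\eta$.

\emph{Step 1: second derivatives.} The second derivatives of $\Theta$ and $g$ are bounded by $N=Cr^{-2}$. For $|a|<s/2$ consider, on $\Omega_{3s/2}$,
\[
\phi(z)=\tfrac12\big(v(z+a)+v(z-a)\big)-N|a|^2 .
\]
Then $\phi\leq\Theta$. Since $\frac12(g(z+a)+g(z-a))\leq g(z)+N|a|^2$, the averaging property shows that $\phi$ is a subsolution. Outside $\supp\eta$ we have $\phi\leq\Theta=v$. Hence $\max(\phi,v)$, extended by $v$, belongs to the family that defines $v$, and so $\phi\leq v$. This says that $v-N|z|^2$ is locally concave. As $v$ is also subharmonic, it is of class $C^{1,1}$, with $\Delta_0v\leq CN$. This is \eqref{ap2}.

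\emph{Step 2: an upper bound.} We claim that
\begin{equation}\label{upper}
v\leq u+t(F-\sigma)+3\Lambda t^2\qquad\text{on }\Omega_s .
\end{equation}
This holds outside $\supp\eta$, because $F-\sigma\geq-2\Lambda$. Suppose that the open set $O\Subset\Omega_s$ where it fails is not empty. Since $u_{(r)}\leq u+\Lambda t^2$ and $\sigma_{(r)}\geq\sigma$, we have
\begin{equation}\label{onO}
(v-g)/t>F+2\Lambda t\qquad\text{on }O .
\end{equation}

In case (a), the function $v-(u+tF)$ attains its maximum at a point of $O$. Apply \eqref{linear} to $v$, with $a^{i\bar j}$ equal to the value of $e^{F/n}u^{i\bar j}$ at this point. The smooth function $u+tF$, plus a constant, touches $v$ from above there. So at this point
\[
ne^{(v-g)/(nt)}\leq a^{i\bar j}(u+tF)_{i\bar j}=e^{F/n}(n-tR_u)\leq ne^{(F+\Lambda t)/n},
\]
which contradicts \eqref{onO}.

In case (b), the function $\tilde v=v+t(\sigma-F)-3\Lambda t^2$ is psh and $O=\{u<\tilde v\}$. By \eqref{onO} and the comparison principle,
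\[
\int_Oe^{F+2\Lambda t}\leq\int_O\det(v_{i\bar j})\leq\int_O\det(\tilde v_{i\bar j})\leq\int_Oe^F ,
\]
which is absurd. This proves \eqref{upper}. In particular $u-2\Lambda t\leq v<u+3\Lambda t$.

\emph{Step 3: the equation.} On $\Omega_{3s}$ we have $v<u+3\Lambda t\leq\Theta$. Suppose that $\det(v_{i\bar j})>e^{(v-g)/t}$ at a point $z_0\in\Omega_{3s}$ where $v$ is twice differentiable, and let $P$ be the second order Taylor polynomial of $v$ at $z_0$. For small $\epsilon$, and then small $\rho$, the function $P+\epsilon(\rho^2/2-|z-z_0|^2)$ is a subsolution below $\Theta$ on the ball $|z-z_0|\leq\rho$. It exceeds $v$ at $z_0$, and it is less than $v$ on the boundary of the ball. This contradicts the maximality of $v$. Hence
\[
\det(v_{i\bar j})=e^{(v-g)/t}
\]
almost everywhere in $\Omega_{3s}$. By \cite{Wang} and Schauder theory, $v$ is smooth there.

\emph{Step 4: the scalar curvature.} Put $\sigma^t=\sigma_{(r)}$, so that
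\[
F_v-\sigma^t=(v-u_{(r)})/t .
\]
From $v\geq\underline v$ we get $F_v\geq-3\Lambda$. Mollify \eqref{upper} and use $v\leq v_{(r)}$. On $\Omega_{4s}$ this gives $F_v\leq F_{(r)}+3\Lambda t\leq2\Lambda$. Finally, by \eqref{mollify} and the inequality of arithmetic and geometric means,
\[
\Delta_v(F_v-\sigma^t)=\frac{n-\Delta_vu_{(r)}}t\leq\frac nt\Big(1-e^{(F_{(r)}-F_v)/n}\Big)\leq\frac{F_v-F_{(r)}}t\leq3\Lambda .\qedhere
\]
\end{proof}

\section{A weighted integral estimate}

Integrals are taken with respect to Lebesgue measure $dV$, unless another measure is shown. We write $|\p h|^2=\sum|h_i|^2$ and $|\nabla h|^2=v^{i\bar j}h_ih_{\bar j}$, so that
\[
\tau^{-1}|\p h|^2\leq|\nabla h|^2\leq w|\p h|^2 .
\]
It is important that the constant in the next estimate does not depend on $k$, on $\kappa$, or on any derivative of $\psi$.

\begin{prop}\label{weighted}
Let $v,\sigma,\psi$ be smooth psh functions on an open set $U$, with $v$ strictly psh. Suppose that
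\[
|F_v|\leq\Lambda,\qquad|\sigma|\leq\Lambda,\qquad\Delta_v(F_v-\sigma)\leq\Lambda,\qquad(\psi_{i\bar j})\geq\kappa I,
\]
where $\kappa>0$. Put $\phi=v-\psi$. Then for all $p,k\geq1$ and every Lipschitz function $\eta$ with compact support in $U$,
\begin{equation}\label{wineq}
\int\eta^2e^{-pk\phi}\tau^pw\leq\frac{C}{\kappa^{p(n-1)+1}}\int\eta^2e^{-pk\phi}+\frac C{k\kappa}\int|\p\eta|^2e^{-pk\phi}\tau^pw,
\end{equation}
where $C=C(n,p,\Lambda)$.
\end{prop}

\begin{proof}
Write $F=F_v$ and set
\[
G=pF-(p+1)\sigma+k\phi,\qquad Q=\log\tau-F-G=\log\tau-(p+1)(F-\sigma)-k\phi .
\]
The inequality of Aubin and Yau \cite{Yau}, for a flat background, reads $\Delta_v\log\tau\geq\Delta_0F/\tau$. Since $\sigma$ and $\psi$ are subharmonic, $\Delta_0G\leq p\Delta_0F+k\tau$. Also $\Delta_v\phi\leq n-\kappa w$. Therefore
\begin{equation}\label{Qineq}
\Delta_vQ\geq\frac{\Delta_0G}{p\tau}+k(\kappa w-C_1),\qquad C_1=n+1+(p+1)\Lambda .
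\end{equation}

We integrate against $\eta^2d\mu$, where $d\mu=e^{pQ+F}dV$. The K\"ahler condition $\p_i(e^Fv^{i\bar j})=0$ gives
\[
\int\eta^2\Delta_vQ\,d\mu\leq-(p-1)\int\eta^2|\nabla Q|^2d\mu+\int|\nabla\eta|^2d\mu .
\]
For the term containing $\Delta_0G$, note that $\tau^{-1}d\mu=e^{(p-1)Q-G}dV$. Integrating by parts in the Euclidean metric, we get
\[
\begin{split}
\int\eta^2\frac{\Delta_0G}\tau\,d\mu
&\geq\int\Big(\eta^2|\p G|^2-(p-1)\eta^2|\p Q||\p G|-2|\eta||\p\eta||\p G|\Big)\frac{d\mu}\tau\\
&\geq-\frac{(p-1)^2}2\int\eta^2|\nabla Q|^2d\mu-2\int|\p\eta|^2w\,d\mu .
\end{split}
\]
Since $(p-1)^2/(2p)\leq p-1$, these two inequalities and \eqref{Qineq} yield
\[
k\int\eta^2(\kappa w-C_1)\,d\mu\leq3\int|\p\eta|^2w\,d\mu .
\]
Let $E=\{\kappa w<2C_1\}$. Then $\kappa w/2\leq\kappa w-C_1+C_1\mathbf 1_E$, so
\[
\frac\kappa2\int\eta^2w\,d\mu\leq C_1\int_E\eta^2d\mu+\frac3k\int|\p\eta|^2w\,d\mu .
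\]
On $E$ we have $\tau\leq C\kappa^{1-n}$ by \eqref{traces}. The measure $d\mu$ is comparable to $\tau^pe^{-pk\phi}dV$, with constants depending only on $p$ and $\Lambda$. This proves \eqref{wineq}.
\end{proof}

Now let $u$ be admissible, and let $v^t$ be given by Proposition \ref{approx}, with traces $\tau_t$ and $w_t$. Proposition \ref{weighted} applies to $v^t$ and $\sigma^t$, with $3\Lambda$ in place of $\Lambda$. By \eqref{traces} and \eqref{ap2},
\begin{equation}\label{poly}
w_t\geq c>0,\qquad\tau_t^pw_t\leq C\,t^{-4(p+n-1)/\alpha}.
\end{equation}
We first use \eqref{wineq} to show that a small power of $1/t$ improves to a uniform bound.

\begin{lem}\label{improve}
Let $p_0=8n^2/\alpha$, and let $W\subset\Omega_{4s}$ be open. Suppose that
\[
\int_W\tau_t^{p_0}\leq A\,t^{-p_0/(4n)}\qquad\text{for all }t\leq t_0 .
\]
Then for all $p\geq1$ and $d>0$,
\[
\int_{W_d}\tau_t^pw_t\leq C(n,\alpha,\Lambda,s,A,d,p)\qquad\text{for all }t\leq t_0 ,
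\]
where $W_d=\{z\in W:\dist(z,\p W)>d\}$.
\end{lem}

\begin{proof}
Choose $t_1\leq t_0$ with $t_1^{1/\alpha}<d/4$. By \eqref{poly} we may assume $t\leq t_1$. For $\lambda\leq t_1$ let $\psi^\lambda$ be the mollification of $v^\lambda$ at radius $\rho=\lambda^{1/\alpha}$. On $W_{d/4}$ we have $|\psi^\lambda-u|\leq4\Lambda\lambda$, and by H\"older's inequality
\[
\Delta_0\psi^\lambda\leq C\rho^{-2n/p_0}\|\tau_\lambda\|_{L^{p_0}(W)}\leq C\lambda^{-1/(2n)} .
\]
By \eqref{mollify}, $\det(\psi^\lambda_{i\bar j})\geq e^{-3\Lambda}$. Hence
\[
(\psi^\lambda_{i\bar j})\geq c\lambda^{(n-1)/(2n)}I\geq c\lambda^{1/2}I .
\]

Let $t\leq\lambda\leq t_1$. Apply Proposition \ref{weighted} to $v^t$ with $\psi=\psi^\lambda$, $k=1/\lambda$ and $\kappa=c\lambda^{1/2}$. Since $k|v^t-\psi^\lambda|\leq7\Lambda$, the weight is bounded above and below. For $0\leq\eta\leq1$ supported in $W_{d/4}$ we obtain
\begin{equation}\label{hole}
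\int\eta^2\tau_t^pw_t\leq C\lambda^{-pn}+C\lambda^{1/2}\int|\p\eta|^2\tau_t^pw_t .
\end{equation}

Put $d_j=\frac d2\big(1+\frac1{j+1}\big)$, and let $I_j$ be the integral of $\tau_t^pw_t$ over $W_{d_j}$. Let $J$ be the largest integer with $2^{-J}t_1\geq t$. For $0\leq j\leq J$ use \eqref{hole} with $\lambda=2^{-j}t_1$ and a cut-off function between $W_{d_j}$ and $W_{d_{j+1}}$, whose gradient is at most $C(j+1)^2$. This gives
\[
I_j\leq C2^{pnj}+C2^{-j/4}I_{j+1},
\]
with $C$ independent of $j$ and $t$. By iteration,
\[
I_0\leq\sum_{j=0}^JC^{j+1}2^{pnj-j(j-1)/8}+C^{J+1}2^{-J(J+1)/8}I_{J+1}.
\]
The series converges. By \eqref{poly}, $I_{J+1}\leq C2^{4(p+n-1)J/\alpha}$, so the last term is also bounded independently of $J$.
\end{proof}

\section{$W^{2,p}$ estimate and CSCK on sublevel sets}

In this section we prove Theorems \ref{main} and \ref{mainma}. Both follow from the next result, which uses only a lower bound of the scalar curvature.

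\begin{thm}\label{w2p}
Let $u$ be admissible and $0<\delta<1$. Let $\psi$ be a psh function on $\Omega$ with $\psi\leq u$ on $\Omega\setminus\Omega_\delta$. There is $\rho=\rho(n,\alpha,\Lambda,\delta)>0$ such that every ball $B$ of radius $\rho$ centered in $\{u<\psi-\delta\}$ lies in $\Omega$, and
\[
\|u\|_{W^{2,p}(B)}\leq C(n,\alpha,\Lambda,\delta,p)\qquad\text{for all }p<\infty .
\]
\end{thm}

\begin{proof}
We call a constant \emph{controlled} if it depends only on $n,\alpha,\Lambda,\delta$, and on the exponent $p$ where one appears. Let $v^t$ be given by Proposition \ref{approx} with $s=\delta/8$. It is defined on $\Omega_{\delta/2}$.

\emph{Step 1: a smooth barrier.} Replacing $\psi$ by $\max(\psi,-\Lambda)$ and using the maximum principle, we may assume $|\psi|\leq\Lambda$. Choose a controlled $r<\delta/4$ with $\Lambda r^\alpha\leq\delta/4$. Put $\kappa=\delta/(4\Lambda^2)$, and on $\Omega_{\delta/2}$ define
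\[
\tilde\psi=\psi_{(r)}+\kappa(|z|^2-\Lambda^2)-\delta/4,\qquad\phi_0=u-\tilde\psi,\qquad U_\ell=\{\phi_0<\ell\}.
\]
Then $(\tilde\psi_{i\bar j})\geq\kappa I$ and $\tilde\psi\geq\psi-\delta/2$. Outside $\Omega_{3\delta/4}$ we have $\tilde\psi\leq u_{(r)}-\delta/4\leq u$. Therefore
\[
U_{-2\Lambda}=\emptyset,\qquad\{u<\psi-\delta\}\subset U_{-\delta/2},\qquad U_0\subset\Omega_{3\delta/4}.
\]
The function $\phi_0$ has a controlled H\"older norm. So if $\ell<\ell'\leq0$ and $\ell'-\ell$ has a controlled lower bound, then $U_{\ell'}$ contains a neighborhood of $U_\ell$ of controlled radius.

Consider the statement
\[
P(\ell):\qquad\int_{U_\ell}\tau_t^pw_t\leq C_p\quad\text{for all }p\geq1\text{ and }t\leq t_0,\text{ with }C_p\text{ controlled.}
\]
It is trivially true for $\ell=-2\Lambda$.

\emph{Step 2: the good region grows.} Put $K=16/\alpha$ and $\epsilon=\alpha/(192n)$. We claim that $P(\ell)$ implies $P((1-\epsilon)\ell)$ whenever $-2\Lambda\leq\ell\leq-\delta/4$.

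Choose $0\leq\eta\leq1$ with controlled Lipschitz norm, equal to $1$ on $\{\ell\leq\phi_0\leq\ell/2\}$, and supported in $\{(1+\epsilon)\ell<\phi_0<0\}$. Apply Proposition \ref{weighted} to $v^t$ and $\tilde\psi$, with
\[
p=p_0,\qquad k=\frac{K}{|\ell|}\log\frac1t .
\]
When $t$ is below a controlled constant, we have $k\geq1$ and $k|v^t-u|\leq1$. After multiplying \eqref{wineq} by $e^{pk\ell}$, we may therefore replace its weight by
\[
e^{-pk(\phi_0-\ell)}=t^{\,pK(\phi_0-\ell)/|\ell|}.
\]

We estimate the right side of \eqref{wineq}. On $\supp\eta$ the weight is at most $t^{-pK\epsilon}$, so the first term is at most $Ct^{-pK\epsilon}$. The second integral has two parts. The part in $U_\ell$ is at most $Ct^{-pK\epsilon}$ by $P(\ell)$. On the part in $\{\phi_0>\ell/2\}$ the weight is at most $t^{pK/2}=t^{8p/\alpha}$, while $\tau_t^pw_t\leq Ct^{-8p/\alpha}$ by \eqref{poly}, since $p\geq n$. So this part is bounded.

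On $\{\ell\leq\phi_0<(1-2\epsilon)\ell\}$ we have $\eta=1$, and the weight is at least $t^{2pK\epsilon}$. Using $P(\ell)$ once more, and $w_t\geq c$, we conclude that
\[
\int_{U_{(1-2\epsilon)\ell}}\tau_t^{p_0}\leq Ct^{-3p_0K\epsilon}=Ct^{-p_0/(4n)} .
\]
By \eqref{poly} the same holds for the remaining $t\leq t_0$. Lemma \ref{improve}, with $W=U_{(1-2\epsilon)\ell}$, now gives $P((1-\epsilon)\ell)$.

\emph{Step 3: conclusion.} After a controlled number of steps we reach $P(-\delta/4)$. Since $v^t\to u$ uniformly, $\Delta_0u$ has a controlled $L^p$ norm on $U_{-\delta/4}$. This set contains a neighborhood of $\{u<\psi-\delta\}$ of controlled radius. The Calder\'on-Zygmund inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\Lambda\geq1$ and $\delta<1$. The function $u$ is admissible of type (a). By Theorem \ref{w2p} and \eqref{traces}, both $\Delta_0u$ and $\sum u^{i\bar i}$ are bounded in every $L^p$ on a ball of controlled radius about any point of $\{u<\psi-\delta\}$.

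We now use the local estimate of Chen and Cheng \cite[Proposition 6.1 of the arXiv version]{CC1}: if $u$ is a smooth solution of \eqref{csck} in $B(1)$ and $p>3n(n-1)$, then $C^{-1}I\leq(u_{i\bar j})\leq CI$ in $B(1/2)$, where $C$ depends only on $n,p,|\underline R|$ and the $L^p(B(1))$ norms of these two traces. After scaling, this gives the first part of \eqref{est} on a smaller ball.

The rest is standard, as in \cite{HZ}. The equation $\Delta_uF_u=-\underline R$ is now uniformly elliptic, and it has divergence form, so $F_u$ has a H\"older bound. Then $u$ has a $C^{2,\gamma}$ bound for some $\gamma>0$ by \cite{Wang}, and Schauder theory bounds the higher derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainma}]
After shrinking $\Omega$, we may assume that it is bounded, that $u\in C^\alpha(\bar\Omega)$, that $f$ is smooth on $\bar\Omega\times\R$, and that $\psi\leq u$ near $\p\Omega$. Put $F=f(z,u)$ and $\sigma=A(|z|^2+e^u)$. If $u$ is smooth, the chain rule gives
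\[
(F_{i\bar j})\leq C\big(I+(u_{i\bar j})+(u_iu_{\bar j})\big)\leq(\sigma_{i\bar j})
\]
for $A$ large, depending only on $f$ and $\sup|u|$. By approximation, $\sigma-F$ is psh for our $u$ as well. So $u$ is admissible of type (b) for some $\Lambda$.

By Theorem \ref{w2p}, near any point of $\{u<\psi\}$ we have $u\in C^{1,\beta}$ for all $\beta<1$. In particular $F$ is Lipschitz there. The theorem of Li, Li and Zhang \cite{LLZ} states that a psh weak solution of $\det(u_{i\bar j})=e^F$, with $F\in C^\gamma$ and $0<\gamma<1$, is of class $C^{2,\gamma}$ if it is of class $C^{1,\beta}$ for some $\beta>\beta_0(n,\gamma)$, where $\beta_0<1$. Hence $u\in C^{2,\gamma}$, and $u$ is smooth by Schauder theory.
\end{proof}

\section{Local regularity and removable singularities}

Here we prove the corollaries. In each case the task is to find a suitable function $\psi$ or a H\"older bound.

\begin{proof}[Proof of Corollary \ref{threshold}]
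On $B(3/2)$ and for small $r$, the hypothesis gives
\[
0\leq u_{(r)}-u\leq C\varepsilon(r)r^{2-2/n},\qquad|D^2u_{(r)}|\leq C\varepsilon(r)r^{-2/n}.
\]
By \eqref{mollify} the determinant of the complex Hessian of $u_{(r)}$ is bounded below. So this Hessian is at least $\kappa I$, where
\[
\kappa=c\,\varepsilon(r)^{1-n}r^{2-2/n}.
\]
Since $\varepsilon(0+)=0$, we can fix $r$ so that $u_{(r)}-u\leq\kappa/64$. For $z_0\in B(1)$ put
\[
\psi=u_{(r)}-\kappa|z-z_0|^2+\kappa/32\qquad\text{on }\{|z-z_0|<1/2\}.
\]
This function is psh. It satisfies $\psi<u$ where $|z-z_0|\geq1/4$, and $\psi(z_0)\geq u(z_0)+\kappa/32$. Apply Theorem \ref{main}, with $\delta=\min(1/4,\kappa/64)$, or Theorem \ref{mainma}.
\end{proof}

\begin{rmk}\label{sharp}
The function \eqref{pog} is of class $C^{1,1-2/n}$ (Lipschitz if $n=2$), so the second part of Corollary \ref{threshold} is sharp. The Calabi ansatz shows the same for the first part. For $0<\epsilon<1$ put
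\[
u=\epsilon\log(1+|z_n|^2)+h(s),\qquad s=(1+|z_n|^2)^{2/(n-1)}|z'|^2,
\]
where $h(0)=0$ and $y=sh'(s)\geq0$ is defined by $\epsilon y^{n-1}+\frac2ny^n=s^{n-1}$. Then $u$ is smooth, and
\[
\det(u_{i\bar j})=\Big(\epsilon+\frac{2y}{n-1}\Big)y^{n-2}y'\,s^{2-n}=1 .
\]
Since $0\leq sy'\leq y\leq Cs^{1-1/n}$, we have $|Du|\leq C$ and $|D^2u|\leq C|z'|^{-2/n}$ on $B(2)$. So these Ricci-flat potentials are bounded in $C^{1,1-2/n}$ (in the Lipschitz norm if $n=2$), uniformly in $\epsilon$. But $u_{n\bar n}(0)=\epsilon$.
\end{rmk}

\begin{proof}[Proof of Corollary \ref{singular}]
Put $S=\Sigma\cap\bar B$, and suppose that the first assertion fails. Then there is $z_0\in\Sigma\cap B$ where $\chi$ exceeds its maximum over $S\cap\p B$. Mollify $\chi$, multiply it by a large constant and add a constant. We may then assume that $\chi$ is smooth and psh on a neighborhood $N$ of $S$, that $\chi(z_0)>u(z_0)$, and, after shrinking $N$, that $\chi<u$ on $N\cap\p B$. Take $\zeta\in C_0^\infty(N)$ with $0\leq\zeta\leq1$ and $\zeta=1$ near $S$, and put
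\[
\psi=u+\epsilon\big(\zeta(\chi-u)-(1-\zeta)\big).
\]
Near $S$ we have $\psi=(1-\epsilon)u+\epsilon\chi$. The rest of $\bar B$ lies in a compact set on which $u$ is smooth and strictly psh. So $\psi$ is psh in $B$ for small $\epsilon>0$. It is continuous, with $\psi<u$ on $\p B$ and $\psi(z_0)>u(z_0)$. By Theorem \ref{mainma}, $u$ is smooth near $z_0$, a contradiction.

For the second assertion, let $B$ be centered at $0$ and suppose that $S$ has two-dimensional measure zero. Then the projection of $S$ to each coordinate line has area zero. By the Hartogs-Rosenthal theorem, $\bar z_i$ can be approximated uniformly on the $i$-th projection by a rational function $h_i$ with poles outside it. The function $\chi=-{\rm Re}\sum z_ih_i(z_i)$ is pluriharmonic near $S$. It vanishes at $0$, and on $S$ it is as close to $-|z|^2$ as we wish. This contradicts the first assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lipschitz}]
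Let $d=\dist(\cdot,\p\Omega)$. By a theorem of Harrington \cite{Har}, there are $b>0$ and a psh function $\varrho$ on $\Omega$ with $C^{-1}d^b\leq-\varrho\leq Cd^b$. So $\Omega$ is hyperconvex, and the solution $u\in C(\bar\Omega)$ exists by \cite{Blocki96}. It is negative in $\Omega$. By Theorem \ref{mainma} with constant $\psi$, it suffices to show that $u$ is H\"older continuous.

Let $\Omega\Subset B(L)$ and $A^n=\sup_\Omega e^f$. For small $\epsilon$, choose a continuous function $0\leq h\leq A^n$ that equals $A^n$ within distance $\epsilon$ of $\p\Omega$ and vanishes beyond distance $2\epsilon$. Let $\phi$ be the psh solution of $\det(\phi_{i\bar j})=h$ in $B(L)$ with zero boundary value. The $L^2$ estimate \cite{CP} gives $|\phi|\leq C\|h\|_{L^2}^{1/n}\leq C\epsilon^{1/(2n)}$. For a large constant $C_1$, independent of $\epsilon$, the maximum in
\[
\max\big(A(|z|^2-L^2),\,C_1\epsilon^{-b}\varrho\big)+\phi
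\]
equals its first entry where $d>\epsilon$. So this function is a nonpositive subsolution, and it lies below $u$. Thus $u\geq-C\epsilon^{-b}d^b-C\epsilon^{1/(2n)}$. Taking $\epsilon=\sqrt d$ gives $|u|\leq Cd^\alpha$ for some $\alpha\in(0,1)$.

For small $a\in\C^n$ and large $C$, the function $u(z+a)+C|a|(|z|^2-L^2)-C|a|^\alpha$ is a subsolution on $\Omega\cap(\Omega-a)$, and it lies below $u$ on the boundary of this set. The comparison principle gives $u\in C^\alpha(\bar\Omega)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{liouville}]
For large $\lambda$, the functions $u^\lambda(z)=\lambda^{-2}u(\lambda z)$ satisfy the hypotheses of Theorem \ref{main} on $B(2)$ with uniform constants, for $\psi=c/2$ and $\delta=\min(1,c/4)$. Fix $z$. For large $\lambda$ we have $u^\lambda(z/\lambda)<\psi-\delta$, and hence $\lambda|D^3u(z)|\leq C_3$. Let $\lambda\to\infty$.
\end{proof}

\section{A singular solution with zero boundary value}

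We prove Theorem \ref{example} by the Gibbons-Hawking ansatz \cite{GH}, which turns harmonic functions on $\R^3$ into solutions by a partial Legendre transform. We place charge along a segment, and concentrate it near one end.

\begin{proof}[Proof of Theorem \ref{example}]
It suffices to obtain the modulus $C\exp(-c|\log r|^\theta)$ for some $c>0$, since $\theta<1$ is arbitrary.

\emph{Step 1: the solution off a line.} For $(\xi,q)\in\C\times\R$ put $\rho=|\xi|$, $m=\sqrt{q^2+\rho^2}$, and
\[
h(\xi,q)=-q\log(m-q)-m .
\]
Off the half-line $\{\xi=0,\ q\geq0\}$ one computes
\[
h_q=-\log(m-q),\qquad h_{qq}=\frac1m,\qquad h_\rho=-\frac\rho{m-q},\qquad4h_{\xi\bar\xi}+h_{qq}=0 .
\]
Let $\nu$ be the probability measure on $[0,1]$ with $\nu([0,\epsilon])=(\log(e/\epsilon))^{-1/\theta}$. Since $\theta<1$, the number $x_*=-\int\log(2s)\,d\nu(s)$ is finite. For $\xi\neq0$ define
\[
H(\xi,p)=\int_0^1h(\xi,p-s)\,d\nu(s),\qquad U(x,\xi)=\sup_{p\in\R}\big(px-H(\xi,p)\big).
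\]
We have $H_{pp}>0$, and $H_p\to\pm\infty$ as $p\to\pm\infty$. So $U$ is smooth on $\R\times\C^*$, and the usual formulas for the Legendre transform give
\begin{equation}\label{legendre}
U_{xx}=\frac1{H_{pp}}>0,\qquad U_{xx}U_{\xi\bar\xi}-|U_{x\xi}|^2=-\frac{H_{\xi\bar\xi}}{H_{pp}}=\frac14 .
\end{equation}

\emph{Step 2: behavior at the line.} For $p\leq0$ the function $H(0,p)$ is finite and convex, with superlinear growth, and its derivative tends to $x_*$ as $p\to0^-$. Define
\[
U(x,0)=\sup_{p\leq0}\big(px-H(0,p)\big).
\]
This is a finite convex function of $x$, and
\begin{equation}\label{flat}
U(x,0)=-H(0,0)\qquad\text{for }x\geq x_* .
\end{equation}
Since $-1\leq h_\rho\leq0$ for $q\leq0$, we have
\begin{equation}\label{Hrho}
H(0,p)-\rho\leq H(\xi,p)\leq H(0,p)\qquad\text{for }p\leq0 .
\end{equation}
In particular $U(x,\xi)\geq U(x,0)$.

For an upper bound, let $|x|\leq X$, let $\rho$ be small, and define $\epsilon$ by
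\[
\log(e/\epsilon)=\big(|\log\rho|/(X+\log3)\big)^\theta .
\]
Then $\epsilon\geq\rho$. We have $h_q\geq-\log3$ for $q\geq-1$, and $h_q\geq\log(2\epsilon/\rho^2)\geq|\log\rho|$ for $q\geq\epsilon$. Hence
\[
H_p(\xi,2\epsilon)\geq\nu([0,\epsilon])\,|\log\rho|-\log3=X .
\]
So the supremum defining $U(x,\xi)$ is attained at some $p\leq2\epsilon$. If $p\leq0$ we use \eqref{Hrho} directly. If $0\leq p\leq2\epsilon$, then $H(\xi,p)\geq H(\xi,0)-2\epsilon\log3$, and we use \eqref{Hrho} at $p=0$. In both cases
\begin{equation}\label{modulus}
0\leq U(x,\xi)-U(x,0)\leq\rho+C\epsilon\leq C\exp(-c|\log\rho|^\theta).
\end{equation}
Thus $U$ is continuous on $\R\times\C$. It is convex in $x$, and it is an increasing convex function of $\log\rho$. So on bounded sets $|U_x|\leq C$ and $|U_\xi|\leq C/\rho$. To compare two points at distance $r$, use these bounds if $\rho\geq\sqrt r$ at both, and use \eqref{modulus} otherwise. This gives the required modulus of continuity on bounded sets.

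\emph{Step 3: the domain.} On $\C^*\times\C$ put
\[
\tilde u(z_1,z_2)=2\big(U(x,\xi)+x\big),\qquad x=\log|z_1|^2,\quad\xi=z_1z_2 .
\]
The local coordinates $(\log z_1,\xi)$ have Jacobian $1$. By \eqref{legendre}, $\tilde u$ is psh with $\det(\tilde u_{i\bar j})=1$ off the line $\{z_2=0\}$. Since $\tilde u$ is continuous, it is psh across the line, and its Monge-Amp\`ere measure puts no mass there. So it is a weak solution on $\C^*\times\C$.

Taking $p=0$ and $p=-2$ in the definition of $U$ gives
\[
U+x\geq|x|-\max\big(H(\xi,0),H(\xi,-2)\big).
\]
The right side tends to $+\infty$ as $|x|+|\xi|\to\infty$, so $\tilde u$ is an exhaustion function of $\C^*\times\C$. Fix a point $(z_1,0)$ with $\log|z_1|^2>x_*$, and a number $b>\tilde u(z_1,0)$. Let $\Omega$ be the component of $\{\tilde u<b\}$ containing this point, and put $u=\tilde u-b$. Then $\Omega$ is bounded and hyperconvex, and $u$ solves the Dirichlet problem. By \eqref{flat}, $u$ is harmonic along a disc in $\{z_2=0\}$ through the chosen point. A $C^2$ solution has positive definite complex Hessian, so $u$ is not $C^2$ there.
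\end{proof}

\begin{rmk}
By Theorem \ref{mainma}, this solution is not locally H\"older continuous. Adding $|z_3|^2+\dots+|z_n|^2$ to $\tilde u$ gives examples in all dimensions. Now exhaust $\Omega$ by smooth strictly pseudoconvex domains, and solve $\det(u_{i\bar j})=1$ on each with zero boundary value. These solutions are smooth by \cite{CKNS}, and they converge locally uniformly to $u$ by the comparison principle. So the H\"older norm in Theorem \ref{main} cannot be replaced by $\sup|u|$, even for Ricci-flat metrics.
\end{rmk}

\end{document}
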